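\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\bar\imath}
\newcommand{\bY}{\mathbf{Y}}
\numberwithin{equation}{section}

\begin{document}
\title{FLUCTUATIONS OF THE TRANSMITTED INFORMATION AND THE DISPERSION OF THE
DELETION CHANNEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest size $M^*(n,\eps)$ of a code of length $n$ which can be
decoded with error probability $\eps$ after each letter has been deleted
independently with probability $d$. For every finite alphabet and every
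$0<d<1$ we prove that
$\log M^*(n,\eps)=nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n)$, where $C$ is the
capacity and $0<V<\infty$. Thus Strassen's normal approximation holds for the
deletion channel, although its capacity is unknown. We also show that $C$ is
continuously differentiable in $d$, and that exactly one stationary input
process achieves it.
\end{abstract}

\section{Introduction}

In communication and data storage, letters may be lost without leaving any
sign of where they stood. The standard model for this is the deletion channel.
Each letter of a word $X=X_1\ldots X_n$ is removed with probability $d$,
independently of the others, and the receiver sees the remaining subsequence
$Y$. One wants to know how many different messages can be sent in this way with
a prescribed probability of error.

\medskip
{\footnotesize Suppose that $0110$ is sent. The word $010$ is received if
either of the two ones is lost and everything else survives. This has
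probability $2d(1-d)^3$. The same word can come from $0010$ or from $1010$. So
the receiver is uncertain both about the lost letter and about its
place.\par}
\medskip

Let $M^*(n,\eps)$ be the largest possible number of messages when the error
probability is at most $\eps$. The growth rate of $M^*(n,\eps)$ is the capacity
$C$. For a discrete memoryless channel, Strassen \cite{Strassen} found the next
term:
\begin{equation}\label{strassen}
\log M^*(n,\eps)=nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n),
\end{equation}
where $\Phi$ is the standard normal distribution function. (For some channels
$V$ takes different values for $\eps<1/2$ and $\eps>1/2$.) The constant $V$ is
called the dispersion. It tells how long a code must be to operate near
capacity. To our knowledge it has been open whether (\ref{strassen}) holds for
the deletion channel, even as to the order of the second term. We prove that it
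holds for every $d$, with a single constant $V$ which is positive and finite.

The reason for $V>0$ is an idea of Bonetto and Matzinger \cite{BM}. They
considered the longest common subsequence of two random words, one of which
contains a letter that cannot be matched. The number of these lost letters is
binomial. They built the rest of the word by dropping in one bit at a time, and
showed that the score grows with a slope which is bounded below even on short
intervals. The score therefore inherits the fluctuation $\sqrt n$ of the
binomial variable. Related arguments appear in \cite{LM,HL}. In our problem the
lost letters are the deleted ones, and the score is the information carried by
the output. As in \cite{BM}, the main work is to control the slope on a short
scale. The new difficulty is that the input is chosen by an optimization, and
its law is not known.

We now recall earlier work. Dobrushin \cite{Dobrushin} proved the coding
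theorem for channels with synchronization errors, and showed that stationary
ergodic inputs suffice. Strong converses for such channels go back to Ahlswede
and Wolfowitz \cite{AW}. No formula for $C$ is known. In the binary case,
Mitzenmacher and Drinea \cite{MD} proved that
\begin{equation}\label{positive}
C\geq (1-d)(\log 2)/9 .
\end{equation}
This bound passes to larger alphabets, since one may use only two letters.
Upper bounds were obtained by Fertonani and Duman \cite{FD} and by Cheraghchi
\cite{Cheraghchi}, among others. Expansions for small $d$ are due to Kalai,
Mitzenmacher and Sudan \cite{KMS} and to Kanoria and Montanari \cite{KM}.
Dalai \cite{Dalai} proved that $C$ is continuous in $d$, and Rahmati and Duman
\cite{RD} that $C/(1-d)$ is non-increasing. We know of no earlier proof that
$C$ is differentiable at every $d$, or that the optimal stationary input is
unique.

Strassen's theorem was developed further by Hayashi \cite{Hayashi} and by
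Polyanskiy, Poor and Verd\'u \cite{PPV}. It has been extended to some channels
with memory, such as the Gilbert--Elliott channel \cite{PPV2}, whose optimal
input is known explicitly. For the deletion channel, the closest work known to
us is that of Morozov and Duman \cite{MoD}, who give bounds on code sizes that
are evaluated numerically at finite lengths.

General accounts of the deletion channel can be found in the surveys
\cite{Mitzenmacher,CR}.

\section{Main result}

We fix an alphabet $\A$ with $q\geq2$ letters and a number $0<d<1$. On an input
$X\in\A^m$ the channel acts as follows:
\begin{enumerate}
\item The variables $\omega_1,\ldots,\omega_m\in\{0,1\}$ are i.i.d.\ and
independent of $X$, with $\Prob(\omega_j=1)=d$.
\item The output $Y$ is the word formed by the letters $X_j$ with
$\omega_j=0$, in their original order.
\end{enumerate}
We write $W(y|x)$ for the probability of the output $y$ given the input $x$.
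If $X$ has law $P$, let $Q_P$ be the law of $Y$. The information density and
the mutual information are
$$
\imath_P(x,y):=\log\frac{W(y|x)}{Q_P(y)},\qquad I(P):=\E\,\imath_P(X,Y).
$$
Logarithms are natural. Let $C_m$ be the maximum of $I(P)$ over the laws on
$\A^m$, and let $P_m^*$ attain it. The capacity is $C=C(d):=\lim_m C_m/m$.

A code of size $M$ consists of $M$ words of $\A^n$ and $M$ disjoint decoding
sets of outputs. Let $M^*(n,\eps)$ be the largest size of a code in which each
codeword is sent into its own decoding set with probability at least $1-\eps$.

\begin{theorem}\label{main}
There is a constant $V=V(q,d)$ with $0<V<\infty$ such that for every
$0<\eps<1$,
$$
\log M^*(n,\eps)=nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n).
$$
The same holds if only the average error over the codewords is required to be
at most $\eps$.
\end{theorem}

The lower bound on $V$ is explicit. It is the variance of one deletion
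indicator times the square of a slope.

\begin{theorem}\label{slopethm}
The function $d\mapsto C(d)$ is continuously differentiable on $(0,1)$, and
$$
V\;\geq\; d(1-d)\,C'(d)^2\;\geq\;\frac{d}{1-d}\,C(d)^2 .
$$
\end{theorem}

For a stationary law $\mu$ on $\A^{\mathbb Z}$, let $\mu_m$ be the law of $m$
consecutive letters. We call $\mu$ \emph{optimal} if $I(\mu_m)/m\to C$.

\begin{theorem}\label{unique}
There is exactly one optimal stationary law $\mu$. It is ergodic, and
$$
V=\lim_{m\to\infty}\frac1m\,\E\,
\mathrm{Var}\bigl[\imath_{\mu_m}(X,Y)\,\big|\,X\bigr],
\qquad X\sim\mu_m .
$$
\end{theorem}

We do not obtain a closed formula for $V$, nor a rate for the error term in
Theorem \ref{main}.

\section{Proof of main theorem}

From now on $K$ denotes a constant which may change from line to line. It
depends only on $q$ and $d$, and stays bounded when $d$ ranges over a compact
subset of $(0,1)$.

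We first separate the number of deletions from their places. Put $Z(0):=X$,
and obtain $Z(j+1)$ by removing from $Z(j)$ one letter at a uniformly chosen
place. This is the scheme of \cite{BM} run backwards. Let $N$ be an independent
binomial variable with parameters $m$ and $d$. Then $(X,Z(N),N)$ has the law of
$(X,Y,\sum_j\omega_j)$, and we identify the two. For $X\sim P$, define
$$
J_P(j):=\E\,\imath_P(X,Z(j)),\qquad
\bi_P:=\imath_P(X,Y)-\E[\imath_P(X,Y)|X],
$$
$$
U(P):=\E\,\bi_P^{\,2},\qquad S(P):=\frac{\partial I(P)}{\partial d}.
$$

\begin{lemma}\label{representation}
The functions $\imath_P$ and $J_P$ do not depend on $d$, and $I(P)=\E J_P(N)$.
Moreover
\begin{equation}\label{cov}
S(P)=\frac{\E[\bi_P\,(N-md)]}{d(1-d)},\qquad
\frac{U(P)}m\geq d(1-d)\Bigl(\frac{S(P)}m\Bigr)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $e(x,y)$ be the number of occurrences of $y$ as a subsequence of $x$. Then
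$W(y|x)=e(x,y)d^{m-|y|}(1-d)^{|y|}$, and the powers of $d$ and $1-d$ cancel in
$\imath_P$. Conditioning on $N$ gives $I(P)=\E J_P(N)$. Differentiating the
binomial weights gives $d(1-d)S(P)=\E[\imath_P(X,Y)(N-md)]$. We may replace
$\imath_P$ by $\bi_P$ here, since $N$ is independent of $X$. The inequality in
(\ref{cov}) is now the Cauchy--Schwarz inequality.
\end{proof}

Thus $S(P)/m$ measures the slope of $J_P$ near $md$, on the scale $\sqrt m$.
The information density has variance of order at least $m$ as soon as this
slope stays away from zero.

\medskip
{\footnotesize The slope depends on the input. If $X$ is uniform on
$\{01,10\}$, then $J_P(0)=\log2$ and $J_P(1)=0$. If $X$ is uniform on
$\{00,11\}$, then $J_P(0)=J_P(1)=\log 2$. In the same way, $J_P$ is nearly flat
around $md$ when $P$ is uniform on a long code with very small error
probability. We have to show that this cannot happen when $I(P)$ is very close
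to $mC$.\par}
\medskip

We will often cut $X$ into consecutive blocks $X^1,\ldots,X^k$, of lengths
$m_b$ and laws $P_b$. Let $Y^b$ be what remains of $X^b$, and let
$\bY:=(Y^1,\ldots,Y^k)$. The next lemma is standard; see
\cite{Dobrushin,FD,KM}. Here $H$ denotes entropy.

\begin{lemma}\label{blocks}
We have $I(P)\leq\sum_bI(P_b)$ and $H(\bY|Y)\leq\sum_b\log(m_b+1)$. For
every $m$,
\begin{equation}\label{Cm}
mC\leq C_m\leq mC+\log(m+1).
\end{equation}
\end{lemma}
\begin{proof}
The word $Y$ is a function of $\bY$, and the channel acts independently on the
blocks. Hence $I(P)\leq I(X;\bY)\leq\sum_bI(P_b)$. The vector $\bY$ is
determined by $Y$ and the lengths $|Y^b|$, which gives the entropy bound. The
first inequality shows that $C_m$ is subadditive, so $C=\inf_mC_m/m$. With $k$
independent blocks of law $P_m^*$ we get
$C_{km}\geq I(X;\bY)-H(\bY|Y)\geq kC_m-k\log(m+1)$. Divide by $k$ and let
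$k\to\infty$.
\end{proof}

The following bound is proved in Section \ref{secprob}.

\begin{lemma}\label{moments}
For every law $P$ on $\A^m$ we have $\E\,\bi_P^{\,4}\leq Km^2$. In particular
$U(P)\leq Km$ and $|S(P)|\leq Km$.
\end{lemma}

\begin{definition}
A law $P$ on $\A^m$ is \emph{nearly optimal} if $I(P)\geq mC-m^{2/5}$.
\end{definition}

The central step is the next lemma, which is proved in Section \ref{secslope}.

\begin{lemma}\label{slope}
The function $C$ is continuously differentiable and
$C'(d)\leq-C(d)/(1-d)$. There is a number $V<\infty$ such that, as
$m\to\infty$, uniformly over the nearly optimal laws $P$ on $\A^m$,
$$
U(P)/m\to V,\qquad S(P)/m\to C'(d).
$$
\end{lemma}

The law $P_m^*$ is nearly optimal by (\ref{Cm}). Applying (\ref{cov}) and
Lemma \ref{slope} to it proves Theorem \ref{slopethm}. By (\ref{positive}), it
follows that $V>0$.

We need four classical facts.
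\begin{itemize}
\item[(F1)] If $X\sim P_m^*$, then $\E[\imath_{P_m^*}(X,Y)|X]=C_m$ almost
surely \cite[Theorem 4.5.1]{Gallager}.
\item[(F2)] (Feinstein \cite{Feinstein}.) For every input law $P$, integer
$M\geq1$ and $\gamma>0$, there is a code of size $M$ whose maximal error is at
most $\Prob(\imath_P(X,Y)\leq\log M+\gamma)+e^{-\gamma}$.
\item[(F3)] Consider a sum of independent variables with total variance $v$,
whose fourth central moments add up to $w$. The distribution function of the
standardized sum is uniformly within $K\sqrt w/v$ of $\Phi$. This is the
Berry--Esseen theorem combined with the Cauchy--Schwarz inequality.
\item[(F4)] For two discrete laws $Q,R$ and $s\geq0$, we have
$Q(\log(Q/R)<-s)\leq e^{-s}$.
\end{itemize}

\paragraph{Proof of Theorem \ref{main}.}
Let $k:=\lfloor n^{2/5}\rfloor$ and $m:=\lfloor n/k\rfloor$. We cut a word of
length $n$ into $k$ blocks of length $m$ and a suffix of length less than $k$.
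By (\ref{Cm}),
\begin{equation}\label{kCm}
kC_m=nC+o(\sqrt n).
\end{equation}

\emph{Lower bound.} Let $P$ be the input law with independent blocks of law
$P_m^*$ and a fixed suffix. Put $B:=-\log\Prob(\bY|Y)\geq0$. Then
$Q_P(Y)=e^B\,\Prob(\bY)$ and $W(Y|X)\geq\Prob(\bY|X)$. Therefore
$$
\imath_P(X,Y)\geq\sum_{b=1}^k\imath_{P_m^*}(X^b,Y^b)-B .
$$
Lemma \ref{blocks} gives $\E B=o(\sqrt n)$. The terms of the sum are i.i.d.\
with mean $C_m$. By (F1) and Lemmas \ref{moments} and \ref{slope}, their
variance is $(V+o(1))m$ and their fourth central moment is at most $Km^2$. By
(F3) and (\ref{kCm}), the sum is asymptotically normal with mean $nC$ and
variance $nV$. Now (F2) with $\gamma=\log n$ gives
\begin{equation}\label{lower}
\log M^*(n,\eps)\geq nC+\sqrt{nV}\,\Phi^{-1}(\eps)-o(\sqrt n).
\end{equation}

\emph{Upper bound.} Take a largest code, and keep only the codewords with the
most frequent suffix. If $M$ of them remain, then
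$\log M\geq\log M^*(n,\eps)-k\log q$. In particular
$\log M\geq nC-O(\sqrt n)$. Let $X$ be a uniformly chosen codeword, and let $P$
be the law of a uniformly chosen one of its $k$ blocks. For a codeword $x$, put
$$
T_x:=\sum_{b=1}^k\imath_P(x^b,Y^b).
$$
When $x$ is sent, this is a sum of independent terms. Let $a(x)$ be its mean,
$v(x)$ its variance, and $w(x)$ the sum of the fourth central moments of its
terms. Then
\begin{equation}\label{avw}
\E a(X)=kI(P),\qquad \E v(X)=kU(P)\leq Kn,\qquad \E w(X)\leq Kn^2/k .
\end{equation}

Fix $0<\eta<1-\eps$. Let $t(x)$ be the least number with
$\Prob(T_x\leq a(x)+t(x))\geq\eps+\eta$. Chebyshev's inequality gives
\begin{equation}\label{cheb}
t(x)\leq\sqrt{v(x)/(1-\eps-\eta)} .
\end{equation}
Let $R$ be the law of $\bY$ under which the $k$ block outputs are independent
with law $Q_P$, and the common suffix passes through the channel independently.
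Then $T_x=\log(\Prob(\bY|x)/R(\bY))$. When $x$ is sent, with probability at
least $\eta$ it is decoded correctly and $T_x\leq a(x)+t(x)$. So its decoding
set has $R$-probability at least $\eta e^{-a(x)-t(x)}$. The decoding sets are
disjoint. Summing over $x$ and using Jensen's inequality, in the manner of
Augustin \cite{Augustin}, we obtain
\begin{equation}\label{converse}
\log M\leq kI(P)+\E t(X)+\log(1/\eta).
\end{equation}
By (\ref{avw}) and (\ref{cheb}), this implies
$I(P)\geq mC-O(\sqrt n/k)$. Since $\sqrt n/k\sim n^{1/10}$ and
$m^{2/5}\sim n^{6/25}$, the law $P$ is nearly optimal for large $n$.

We claim that $v(X)/n\to V$ in probability. Fix $\rho>0$, and take any subcode
which contains at least $\rho M$ codewords. Let $P'$ be its block law. The
argument just given shows that $P'$ is nearly optimal. Also $P'\leq P/\rho$.
Hence
$$
\imath_P(x,y)-\imath_{P'}(x,y)=\log\frac{Q_{P'}(y)}{Q_P(y)}\leq\log\frac1\rho .
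$$
By (F4), the second moment of this difference under $Q_{P'}$ is bounded in
terms of $\rho$. So, by the triangle inequality and Lemma \ref{slope}, the
average of $v(x)$ over the subcode is
$$
k\bigl(\sqrt{U(P')}+O(1)\bigr)^2=(V+o(1))n .
$$
For fixed $\zeta>0$, it follows that neither $\{x:v(x)>(V+\zeta)n\}$ nor
$\{x:v(x)<(V-\zeta)n\}$ can contain $\rho M$ codewords when $n$ is large. This
proves the claim.

By the claim and (\ref{avw}), all but $o(M)$ codewords satisfy
$v(x)=(V+o(1))n$ and $w(x)\leq n^2/\sqrt k$. For these, (F3) gives
$t(x)=\sqrt{nV}\,\Phi^{-1}(\eps+\eta)+o(\sqrt n)$. The other codewords
contribute at most $o(\sqrt n)$ to $\E t(X)$, by (\ref{cheb}), (\ref{avw}) and
the Cauchy--Schwarz inequality. Inserting this and (\ref{kCm}) in
(\ref{converse}), we get
$$
\log M^*(n,\eps)\leq nC+\sqrt{nV}\,\Phi^{-1}(\eps+\eta)+o(\sqrt n).
$$
Letting $\eta\to0$ gives the bound which matches (\ref{lower}).

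Finally, in a code with average error at most $\eps$, a proportion at least
$\eta/(\eps+\eta)$ of the codewords have error at most $\eps+\eta$. Hence the
result also holds for the average error.\ \rule{0.5em}{0.5em}

\section{Slope of $J_P(\cdot)$}\label{secslope}

In this section we prove Lemma \ref{slope} and Theorem \ref{unique}. There are
three steps.
\begin{itemize}
\item For a nearly optimal law, the slope and the variance per letter hardly
change when we pass to a much shorter window. By repeating this, we can read
them off from windows of bounded length.
\item There is only one optimal stationary law. So the bounded windows of all
nearly optimal laws look alike, and the slope has a limit.
\item This limit is $C'(d)$, which is negative.
\end{itemize}

For $X\sim P$ of length $m$, let $P^{[\ell]}$ be the law of the window
$X_{t+1}\ldots X_{t+\ell}$, where $t$ is independent of $X$ and uniform on
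$\{0,\ldots,m-\ell\}$.

\begin{lemma}\label{step}
Let $m$ be large and $m^{3/5}\leq\ell\leq m^{4/5}$. If $P$ is nearly optimal on
$\A^m$, then $P^{[\ell]}$ is nearly optimal on $\A^\ell$, and
$$
\Bigl|\frac{U(P)}m-\frac{U(P^{[\ell]})}\ell\Bigr|
+\Bigl|\frac{S(P)}m-\frac{S(P^{[\ell]})}\ell\Bigr|\leq Km^{-1/40}.
$$
\end{lemma}
\begin{proof}
Write $\bar P:=P^{[\ell]}$. Choose an offset $\sigma$ uniformly in
$\{0,\ldots,\ell-1\}$, independently of everything else. Cut $X$ after the
positions $\sigma,\sigma+\ell,\sigma+2\ell,\ldots$. This gives full blocks of
length $\ell$ and at most two shorter end blocks. Each window of length $\ell$
is a full block with probability $1/\ell$. So the expected number of full
blocks is $\kappa:=(m-\ell+1)/\ell$, and the expected total length of the end
blocks is $m-\kappa\ell$.

For a full block put $\imath_b:=\imath_{\bar P}(X^b,Y^b)$. For an end block put
$\imath_b:=\imath_{P_b}(X^b,Y^b)$. Let $T:=\sum_b\imath_b$. Applying (\ref{Cm})
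to the end blocks gives
\begin{equation}\label{ET}
\E T\leq mC+\kappa\bigl(I(\bar P)-\ell C\bigr)+2\log m .
\end{equation}
Given $\sigma$, let $R$ be the product of the output laws which appear in the
denominators of the $\imath_b$. Then
\begin{equation}\label{BBB}
\imath_P(X,Y)-T=B_1-B_2-B_3,
\end{equation}
where, with all probabilities taken given $\sigma$,
$$
B_1:=-\log\Prob(\bY|X,Y),\quad B_2:=-\log\Prob(\bY|Y),\quad
B_3:=\log\frac{\Prob(\bY)}{R(\bY)} .
$$
The variables $B_1$ and $B_2$ are non-negative. Their means are conditional
entropies, so by Lemma \ref{blocks}
$$
\E B_1\leq\E B_2\leq Km^{2/5}\log m .
$$
The mean of $B_3$ is an average of relative entropies, and so is non-negative.
Taking expectations in (\ref{BBB}), we find
\begin{equation}\label{B3}
0\leq\E B_3\leq\E T-I(P).
\end{equation}

Since $P$ is nearly optimal, (\ref{ET}) and (\ref{B3}) give
$$
I(\bar P)-\ell C\geq-\frac{m^{2/5}+2\log m}\kappa\geq-2\ell m^{-3/5}
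\geq-\ell^{2/5}.
$$
So $\bar P$ is nearly optimal. On the other hand,
$I(\bar P)-\ell C\leq\log m$ by (\ref{Cm}). Thus (\ref{ET}) and (\ref{B3}) also
give $\E B_3\leq Km^{2/5}\log m$. By (F4), the negative part of $B_3$ has mean
at most $1$. We conclude that $\E|\imath_P(X,Y)-T|\leq Km^{2/5}\log m$.

Put $\bar T:=T-\E[T|X,\sigma]$ and $G:=\bi_P-\bar T$. Then
$\E|G|\leq Km^{2/5}\log m$. Given $X$ and $\sigma$, the variable $\bar T$ is a
sum of at most $m/\ell+2$ independent centered terms. The fourth moment of a
sum of $k$ such terms is at most $3k$ times the sum of their fourth moments.
Averaging, and applying Lemma \ref{moments} to $\bar P$ and to the end blocks,
we get
$$
\E\bar T^4\leq K(m/\ell)(\kappa+2)\ell^2\leq Km^2 .
$$
Hence $\E G^4\leq Km^2$. H\"older's inequality now yields
\begin{equation}\label{G}
\E G^2\leq(\E|G|)^{2/3}(\E G^4)^{1/3}\leq Km^{14/15}(\log m)^{2/3}
\leq Km^{19/20}.
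\end{equation}
The conditional independence of the blocks also gives
$$
\E\bar T^2=\kappa U(\bar P)+O(\ell),\qquad
\frac{\E[\bar T(N-md)]}{d(1-d)}=\kappa S(\bar P)+O(\ell),
$$
where the error terms come from the end blocks. By (\ref{G}) and the
Cauchy--Schwarz inequality, the left sides differ from $U(P)$ and $S(P)$ by at
most $Km^{1-1/40}$. Since $\kappa\ell/m=1+O(m^{-1/5})$, the lemma follows.
\end{proof}

We turn to the second step. For stationary $\mu$, the sequence $I(\mu_m)$ is
subadditive by Lemma \ref{blocks}. So $\mu$ is optimal if and only if
\begin{equation}\label{optimal}
I(\mu_m)\geq mC\qquad\text{for all }m.
\end{equation}

\medskip
{\footnotesize Suppose that there were two optimal laws. The sender could
switch from one to the other at a place chosen among $m$ possibilities. The
receiver would see the change in the statistics of the output. The deletions
blur the original place of the switch by about $\sqrt m$, so each switch would
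carry about $\frac12\log m$ extra information. Three switches would then exceed
what (\ref{Cm}) allows. This is a form of Landau's argument against the
coexistence of phases in one dimension \cite{Landau}.\par}
\medskip

Here is the precise construction. Let $\mu^0\neq\mu^1$ be two ergodic
stationary laws, and let $n:=12m$. Choose $t_1,t_2,t_3$ independently, with
$t_b$ uniform on $\{3bm+1,\ldots,3bm+m\}$. Cut $\{1,\ldots,n\}$ after these
three positions. Fill the four intervals with independent samples from
$\mu^0,\mu^1,\mu^0,\mu^1$, in this order. Call the resulting input $X$. Let
$s_b$ be the number of surviving letters among the first $t_b$. We prove in
Section \ref{secprob} that the receiver can locate the switches in the output:

\begin{lemma}\label{switch}
For $b=1,2,3$ we have $H(s_b|Y)=o(\log m)$ as $m\to\infty$.
\end{lemma}

\begin{lemma}\label{atmostone}
There is at most one optimal stationary law, and it is ergodic.
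\end{lemma}
\begin{proof}
Mutual information is continuous and concave in the input law. So by
(\ref{optimal}) the optimal laws form a compact convex set. Suppose that an
optimal $\mu$ is a non-trivial mixture of two stationary laws. Then $I(\mu_m)$
exceeds the corresponding average of their informations by at most $\log2$.
Neither law has rate above $C$, so both are optimal. The extreme points of the
set of optimal laws are therefore extreme among all stationary laws, that is,
ergodic. By the Krein--Milman theorem, it is enough to exclude two distinct
ergodic optimal laws $\mu^0,\mu^1$.

Use them in the construction above. Write $\mathbf t:=(t_1,t_2,t_3)$, and let
$\bY$ consist of the outputs of the four intervals. Given $X$, the word $Y$ is
independent of $\mathbf t$. Also $\bY$ is determined by $Y,s_1,s_2,s_3$. By
Lemma \ref{switch},
\begin{align*}
C_n\geq I(X;Y)=I(X,\mathbf t;Y)&\geq I(X,\mathbf t;\bY)-H(\bY|Y)\\
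&=I(X;\bY|\mathbf t)+I(\mathbf t;\bY)-o(\log m).
\end{align*}
Given $\mathbf t$ the four pieces are independent, so (\ref{optimal}) gives
$I(X;\bY|\mathbf t)\geq nC$. Given $t_b$, the variable $s_b$ is binomial with
parameters $t_b$ and $1-d$. Hence the integer variable
$t_b-\lfloor s_b/(1-d)\rfloor$ has second moment at most $Km$, and so has
entropy at most $\frac12\log m+K$. It follows that
$$
I(\mathbf t;\bY)\geq3\log m-\sum_{b=1}^3H(t_b|s_b)\geq\tfrac32\log m-K .
$$
Thus $C_n\geq nC+(\frac32-o(1))\log m$. As $n=12m$, this contradicts
(\ref{Cm}) for large $m$.
\end{proof}

\begin{lemma}\label{limits}
An optimal stationary law exists. There are finite numbers $V$ and $S$ such
that $U(P)/m\to V$ and $S(P)/m\to S$, uniformly over the nearly optimal laws
$P$ on $\A^m$.
\end{lemma}
\begin{proof}
Fix a large integer $\ell_0$ and put
$\ell_{i+1}:=\lceil\ell_i^{5/4}\rceil$. Then
$\ell_{i+1}^{3/4}\leq\ell_i\leq\ell_{i+1}^{4/5}$. Let $P_m$ be any sequence of
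nearly optimal laws on $\A^m$, for instance $P_m^*$. Let $j=j(m)$ be the
largest index with $\ell_j\leq m^{4/5}$. Then $\ell_j\geq m^{3/5}$. Define
$$
P_{m,j}:=P_m^{[\ell_j]},\qquad P_{m,i}:=(P_{m,i+1})^{[\ell_i]}
\quad\text{for }i<j .
$$
By Lemma \ref{step}, all these laws are nearly optimal. Summing the errors in
that lemma gives
\begin{equation}\label{chain}
\Bigl|\frac{U(P_m)}m-\frac{U(P_{m,i})}{\ell_i}\Bigr|\leq K\ell_i^{-1/40},
\end{equation}
and likewise for $S$.

Take any subsequence along which $P_{m,i}$ converges, for every $i$, to a law
$\nu_i$. The law $P_{m,i}$ is that of a window of $X\sim P_m$ at an independent
random position. This position is a sum of independent variables, one of which
is uniform on $m-\ell_j+1$ consecutive integers. Shifting it by one changes its
law by at most $1/(m-\ell_j+1)$ in total variation, and this tends to zero.
Hence, under $\nu_i$, any two windows of equal length have the same law. Since
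$\nu_i=(\nu_{i+1})^{[\ell_i]}$, the $\nu_i$ are the marginals of one stationary
law. By continuity $I(\nu_i)\geq\ell_iC-\ell_i^{2/5}$, so this law is optimal.

By Lemma \ref{atmostone}, it is the same law $\mu$ for every such subsequence.
Therefore $P_{m,i}\to\mu_{\ell_i}$ for each $i$. At fixed length, $U(P)$ and
$S(P)$ are continuous in $P$. This includes the boundary of the simplex: since
$Q_P(y)\geq P(x)W(y|x)$, the contribution of a word $x$ tends to zero with
$P(x)$. So (\ref{chain}) gives
$$
\limsup_{m\to\infty}\Bigl|\frac{U(P_m)}m-\frac{U(\mu_{\ell_i})}{\ell_i}\Bigr|
\leq K\ell_i^{-1/40}.
$$
It follows that $U(\mu_{\ell_i})/\ell_i$ is a Cauchy sequence, and that
$U(P_m)/m$ tends to its limit $V$. This limit does not depend on the sequence
$P_m$, which gives the uniformity. The same argument applies to $S$.
\end{proof}

By (\ref{optimal}), the marginals of the optimal law are nearly optimal. So
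Lemmas \ref{atmostone} and \ref{limits} prove Theorem \ref{unique}.

For the last step we use an inequality of Rahmati and Duman \cite{RD}. Its
proof is short, and we include it.

\begin{lemma}\label{thinning}
If $d<d'<1$, then $C(d')\leq\frac{1-d'}{1-d}\,C(d)$.
\end{lemma}
\begin{proof}
Put $\lambda:=(1-d')/(1-d)$. Deleting with probability $d'$ can be done in two
rounds. First keep each letter with probability $\lambda$, which gives a word
$X'$. Then send $X'$ through the channel with parameter $d$. By data processing
and (\ref{Cm}),
$$
I(X;Y)\leq I(X';Y)\leq H(|X'|)+\E\,C_{|X'|}(d)\leq\lambda mC(d)+2\log(m+1).
$$
Maximize over the law of $X$, divide by $m$, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slope}]
Write $I_d(P)$ to show the dependence on $d$. Recall that $\imath_P$ does not
depend on $d$. Put $\xi_j:=(\omega_j-d)/(d(1-d))$. Differentiating the law of
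$\omega$ twice gives
$$
\frac{\partial^2I_d(P)}{\partial d^2}
=\E\Bigl[\bi_P\sum_{i\neq j}\xi_i\xi_j\Bigr].
$$
The double sum has second moment at most $Km^2$. By Lemma \ref{moments}, for
small $|h|$,
\begin{equation}\label{taylor}
I_{d+h}(P)=I_d(P)+hS(P)+O(h^2m^{3/2}),
\end{equation}
uniformly in $P$ and locally uniformly in $d$. Here $S(P)$ is evaluated at $d$.

Choose $m:=\lceil|h|^{-4/3}\rceil$. Let $P$ maximize $I_d$ and let $P'$
maximize $I_{d+h}$ on $\A^m$. By (\ref{taylor}),
\begin{equation}\label{sandwich}
hS(P)-Kh^2m^{3/2}\leq C_m(d+h)-C_m(d)\leq hS(P')+Kh^2m^{3/2}.
\end{equation}
The first derivative of the information is bounded by $Km$. Hence
$I_d(P')\geq I_d(P)-Km|h|\geq mC(d)-Km^{1/4}$. So both $P$ and $P'$ are nearly
optimal at $d$ when $|h|$ is small. We have
$$
h^2\sqrt m+\frac{\log(m+1)}m\leq K|h|^{5/4}.
$$
Dividing (\ref{sandwich}) by $m$, and using (\ref{Cm}) and Lemma \ref{limits},
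we obtain $C(d+h)-C(d)=hS+o(h)$. Thus $C'(d)$ exists and equals $S$. Lemma
\ref{thinning} gives $C'(d)\leq-C(d)/(1-d)$.

It remains to show that $C'$ is continuous. Adding the left inequalities of
(\ref{sandwich}) for $h>0$ and for $-h$, we get, locally uniformly in $d$,
$$
C(d+h)+C(d-h)-2C(d)\geq-Kh^{5/4}.
$$
Apply this at the centres $d\pm2^{-i}h$ with step $2^{-i}h$, for
$i=1,2,\ldots$. It compares the difference quotients at $d$ with steps
$2^{1-i}h$ and $2^{-i}h$. Summing over $i$ gives
$$
\frac{C(d)-C(d-h)}h-Kh^{1/4}\leq C'(d)\leq\frac{C(d+h)-C(d)}h+Kh^{1/4}.
$$
For fixed $h$ the two outer expressions are continuous in $d$, and both tend to
$C'(d)$ as $h\to0$. So $C'$ is both lower and upper semicontinuous.
\end{proof}

\section{Bounds for the probabilities}\label{secprob}

Two proofs were postponed. The first uses the resampling method of Efron and
Stein, which Steele \cite{Steele} applied to common subsequences.

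\medskip
\begin{proof}[Proof of Lemma \ref{moments}]
Let $Y^{(j)}$ be the output obtained when $\omega_j$ is replaced by an
independent copy. We first show that for every input law $P$, with $Q:=Q_P$,
\begin{equation}\label{ratio}
\sum_{j=1}^m\E\Bigl(\log\frac{Q(Y^{(j)})}{Q(Y)}\Bigr)^4\leq Km .
\end{equation}
The pair $(Y,Y^{(j)})$ is exchangeable. So it is enough to bound the positive
parts of the logarithms.

By an \emph{edit} we mean the removal of the letter at a given place, or the
insertion of a given letter at a given place. For an edit $e$ of $y$, put
$r_e(y):=Q(ey)/Q(y)$. A word of length at most $m$ arises from at most
$(q+1)(m+1)$ pairs $(y,e)$. Since $Y$ has law $Q$,
$$
\E\sum_er_e(Y)\leq\sum_y\sum_eQ(ey)\leq(q+1)(m+1).
$$
Flipping $\omega_j$ performs one edit of $Y$. Let $g_e$ be the number of
indices $j$ which perform the edit $e$. Two different indices can perform the
same edit only if they, and all indices between them, are deleted. Therefore
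$$
\E\sum_eg_e^2\leq m+2m\sum_{s\geq1}d^{\,s}\leq Km .
$$
Finally $(\log_+r)^4\leq K\sqrt r$ and $2g\sqrt r\leq g^2+r$. So the left side
of (\ref{ratio}) is at most $K\,\E\sum_e(g_e^2+r_e(Y))\leq Km$, as claimed.

Apply (\ref{ratio}) to $P$, and also to the point mass at each $x$, whose
output law is $W(\cdot|x)$. Averaging the latter bounds over $x\sim P$, we
obtain
$$
\sum_{j=1}^m\E\bigl(\imath_P(X,Y)-\imath_P(X,Y^{(j)})\bigr)^4\leq Km .
$$
Now $\bi_P=\sum_jD_j$, where
$$
D_j:=\E\bigl[\imath_P(X,Y)-\imath_P(X,Y^{(j)})\,\big|\,
X,\omega_1,\ldots,\omega_j\bigr]
$$
are martingale differences. Burkholder's inequality \cite{Burkholder} states
that $\E(\sum_jD_j)^4\leq K\,\E(\sum_jD_j^2)^2$. With Jensen's inequality, this
gives
$$
\E\,\bi_P^{\,4}\leq Km\sum_j\E D_j^4\leq Km^2 .
$$
The bound on $U(P)$ follows, and the bound on $S(P)$ then follows from
(\ref{cov}).
\end{proof}

For Lemma \ref{switch} we need to know that different inputs give different
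outputs. For a stationary law $\mu$ and a finite word $u$, let $\varphi_\mu(u)$
be the probability that the output of $X_1X_2\ldots$ begins with $u$.

\begin{lemma}\label{injective}
If $\mu^0\neq\mu^1$, then $\varphi_{\mu^0}(u)\neq\varphi_{\mu^1}(u)$ for some
word $u$.
\end{lemma}
\begin{proof}
Suppose that the two infinite outputs have the same law. Fix letters
$u_1,\ldots,u_r$. For $t_1,\ldots,t_r\geq1$, let $a(t_1,\ldots,t_r)$ be the
difference between the $\mu^0$- and $\mu^1$-probabilities of the event
$$
X_{t_1}=u_1,\quad X_{t_1+t_2}=u_2,\quad\ldots,\quad X_{t_1+\cdots+t_r}=u_r .
$$
Let $\tau_j$ be the position of the $j$-th surviving letter. The gaps between
survivors are i.i.d.\ and independent of $X$. Comparing the output letters at
the places $j_1,j_1+j_2,\ldots$, we find that for all $j_1,\ldots,j_r\geq1$,
$$
\sum_{t_1,\ldots,t_r}a(t_1,\ldots,t_r)\prod_{i=1}^r\Prob(\tau_{j_i}=t_i)=0 .
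$$
Multiply by $\prod_iz_i^{j_i-1}$, with $0\leq z_i<1$, and sum over the $j_i$.
The sums converge absolutely, and
$$
\sum_{j\geq1}z^{j-1}\Prob(\tau_j=t)=(1-d)\bigl(d+(1-d)z\bigr)^{t-1}.
$$
So the power series $\sum a(t_1,\ldots,t_r)\prod_iw_i^{t_i-1}$ vanishes on
$[d,1)^r$. Its coefficients are bounded, so it is analytic on $(-1,1)^r$, and
they must all be zero. In particular $a(1,\ldots,1)=0$ for every choice of the
letters. This means that $\mu^0=\mu^1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{switch}]
Take $u$ from Lemma \ref{injective}, and let $r$ be its length. If $X$ has an
ergodic law $\mu$, then the pair $(X,\omega)$ is ergodic, because $\omega$ is
i.i.d.\ and independent of $X$. Consider the event that position $t$ survives
and that the first $r$ survivors from $t$ onwards spell $u$. It has probability
$(1-d)\varphi_\mu(u)$. By the ergodic theorem, $u$ almost surely has frequency
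$\varphi_\mu(u)$ in the output, whether we read to the right or to the left
from the origin.

Fix $b$, and let $c$ be the midpoint of $\varphi_{\mu^0}(u)$ and
$\varphi_{\mu^1}(u)$. Assume that the frequency is larger on the left of the
$b$-th switch; otherwise change the sign of $F$ below. Put
$$
s_-:=\lfloor(1-d)(3b-1)m\rfloor,\qquad s_+:=\lfloor(1-d)(3b+2)m\rfloor,
$$
and let $s_0:=0$ and $s_4:=|Y|$. By the law of large numbers, with probability
tending to one,
\begin{equation}\label{window}
s_{b-1}<s_-<s_b<s_+<s_{b+1}-r .
\end{equation}
For $s_-\leq s\leq s_+$, define
$$
F(s):=\sum_{i=s_-}^s\bigl(\mathbf 1\{Y_i\ldots Y_{i+r-1}=u\}-c\bigr).
$$
Let $\hat s$ be the first point at which $F$ is maximal, with $\hat s:=0$ if
$Y$ is too short. This is a function of $Y$.

Condition on $t_1,t_2,t_3$. Extend the sample on the left of the $b$-th switch
indefinitely to the left, and the sample on its right indefinitely to the
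right, each according to its stationary law and with fresh deletions. Seen from
the switch, the output is then a two-sided infinite word whose law depends
neither on $m$ nor on $t_1,t_2,t_3$. Extend $F(s)-F(s_b)$ to all integers $s$
using this word. On the event (\ref{window}), the extension agrees with the
original function on $[s_-,s_+]$.

The increments of the extension have a positive limiting average on the left
and a negative one on the right. So it tends to $-\infty$ almost surely in both
directions. The variable
$$
\Delta:=\max\{|s-s_b|:F(s)\geq F(s_b)\}
$$
is therefore finite, and its law does not depend on $m$. On (\ref{window}) we
have $|\hat s-s_b|\leq\Delta$. Given $\hat s$, we can describe $s_b$ by saying
whether $|\hat s-s_b|\leq A$, and then listing it among $2A+1$ or $n+1$ values.
Hence, for every fixed integer $A$,
$$
H(s_b|Y)\leq\log2+\log(2A+1)+\bigl(\Prob(\Delta>A)+o(1)\bigr)\log(n+1).
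$$
Divide by $\log m$, let $m\to\infty$, and then let $A\to\infty$.
\end{proof}

\end{document}
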